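\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amssymb,mathtools,lmodern}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Phibar}{\overline{\Phi}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}

\begin{document}

\title[The Berry-Esseen constant for symmetric summands]
{On the optimal Berry-Esseen constant\\ for symmetric summands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sum of independent symmetric random variables with Lyapunov
ratio $L$, the Kolmogorov distance to the normal law with the same mean and
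variance is proved to be less than $L/\sqrt{2\pi}$. The constant is
optimal. The summands may have different laws, and neither their number
nor $L$ is restricted. Thus the inequality conjectured by Kolmogorov in
1953, and refuted for general summands by Esseen in 1956, is true in the
symmetric case.

The main tool is a pointwise comparison of a weighted sum of random signs
with its zero bias transform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{Aim}
Hipp and Mattner~\cite{HM} found the optimal Berry-Esseen constant for
symmetric binomial laws. Mattner and Schulz~\cite{MS}, who extended this
to symmetric hypergeometric laws, point out how rarely a Berry-Esseen
inequality is known with its optimal constant, and they present their
theorem as evidence on what to expect for less special laws. The purpose
of this paper is to show that the constant of~\cite{HM} is valid for
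\emph{all} sums of independent symmetric random variables.

\subsection{Background: Berry-Esseen with or without symmetry}
\label{Sub:Background}
We write $\Phi$ and $\phi$ for the standard normal distribution function
and density, $\Phibar\coloneqq1-\Phi$, and
\[
 c\coloneqq\phi(0)=\frac1{\sqrt{2\pi}}=0.398942\ldots.
\]
Let $X_1,\ldots,X_n$ be independent centred random variables with finite
third moments and with $\sigma^2\coloneqq\sum_i\E X_i^2>0$. Let $F$ be the
distribution function of $\sigma^{-1}\sum_iX_i$, and let
\[
 L\coloneqq\frac1{\sigma^3}\sum_{i=1}^n\E|X_i|^3
\]
be the Lyapunov ratio. By the Berry-Esseen theorem, there is a smallest
absolute constant $C$ with $\|F-\Phi\|_\infty\le CL$.
Kolmogorov~\cite{Kol} conjectured that $C=c$, the value suggested by the
symmetric binomial laws. Esseen~\cite{Ess} used slightly asymmetric
binomial laws to show that
\[
 C\ \ge\ C_{\mathrm E}\coloneqq\frac{\sqrt{10}+3}{6\sqrt{2\pi}}=0.4097\ldots.
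\]
In the other direction, Shevtsova~\cite{Shev2013} gives $C\le0.5583$, and
$0.4690$ for i.i.d.\ summands. The constant $C_{\mathrm E}$ is valid for
all binomial laws by Schulz~\cite{Schulz}, and for arbitrary i.i.d.\
summands with $n\ge2\lceil\exp(10^{17})\rceil$ by He and Cheng~\cite{HC}.

Esseen's example leaves Kolmogorov's conjecture open for \emph{symmetric}
summands, meaning that each $X_i$ has the same law as $-X_i$. Here bounds
of the form
\begin{equation}\label{Eq:asymptotic}
 \|F-\Phi\|_\infty\le cL+o(L)\qquad\text{for }L\to0
\end{equation}
are known from the work of Prawitz~\cite{Prawitz} in the i.i.d.\ case,
Bentkus~\cite{Bentkus}, Chistyakov~\cite{Chist}, and
Shevtsova~\cite{ShevSym}. We show that no remainder term is needed.

\subsection{The main result}

\begin{Thm}\label{Thm:Main}
{\rm\textbf{(a)}} Let $n\in\N$, and let $X_1,\ldots,X_n,F,L$ be as in
subsection~{\rm\ref{Sub:Background}}, with every $X_i$ symmetric. Then
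\begin{equation}\label{Eq:Main}
 \|F-\Phi\|_\infty\ <\ \frac{L}{\sqrt{2\pi}}.
\end{equation}

\noindent{\rm\textbf{(b)}} The constant $1/\sqrt{2\pi}$ cannot be
lowered, not even for i.i.d.\ summands.
\end{Thm}

A \emph{Rademacher sum} is a random variable $\sum_ia_i\epsilon_i$ with
real weights $a_i$ and independent signs $\epsilon_i$, each uniformly
distributed on $\{-1,1\}$. The proofs of Theorem~\ref{Thm:Main} and of the
next remark conclude section~\ref{Sec:General}.

\begin{Rem}\label{Rem:Main}
{\rm\textbf{(a)}} For a Rademacher sum with $\sum_ia_i^2=1$, we get
\[
 \|F-\Phi\|_\infty<c\sum_i|a_i|^3\le c\max_i|a_i|.
\]

\noindent{\rm\textbf{(b)}} Let the law of $(Y_1,\ldots,Y_n)$ be invariant
under all sign changes of the coordinates, and let
$V\coloneqq(\sum_iY_i^2)^{1/2}>0$ almost surely. Then, without any
independence or moment assumption,
\[
 \sup_{x\in\R}\Big|\PP\Big(\sum_iY_i\le xV\Big)-\Phi(x)\Big|
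 \ \le\ c\,\E\sum_i\frac{|Y_i|^3}{V^3}.
\]
\end{Rem}

For equal weights, Remark~\ref{Rem:Main}(a) is the inequality
of~\cite[Corollary~1.2]{HM}. For general weights, Keller and
Klein~\cite{KK} prove refined Berry-Esseen bounds by Fourier methods. They
conjecture the bound $\Phi(\max_i|a_i|)-\frac12$, which is slightly
smaller than ours for equal weights, but can be of larger order otherwise.

Theorem~\ref{Thm:Main} does not determine the constant $C$ for asymmetric
summands, nor H\"oglund's constant for sampling without replacement
discussed in~\cite{MS}. Also, bounds involving
$\sum_i(\E X_i^2)^{3/2}$ besides $L$, as in~\cite{ShevSym,Shev2013}, can
be better than~\eqref{Eq:Main} for summands far from two-point laws.

\subsection{The method of proof}
By symmetry we have $\Phi(x)-F(x-)=F(-x)-\Phi(-x)$, so that
$\|F-\Phi\|_\infty=\sup(F-\Phi)$. This supremum is attained if it is
positive, since $F-\Phi$ is upper semicontinuous and vanishes at infinity.
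Hence \eqref{Eq:Main} is equivalent to
\begin{equation}\label{Eq:Goal}
 \Delta(x)\coloneqq F(x)-\Phi(x)<cL\qquad\text{for }x\in\R.
\end{equation}

Section~\ref{Sec:Rad} proves \eqref{Eq:Goal} for a Rademacher sum $S$ with
variance $1$. The function $R(x)=\E(S;S>x)$ is the density of the zero
bias transform of $S$ in the sense of Goldstein and Reinert~\cite{GR}. The
central step is Lemma~\ref{Lem:Key}, which strengthens the inequality
\[
 \Big|F(x)-\int_{-\infty}^xR(t)\dd t\Big|\ \le\ L\,R(x)
 \qquad\text{for }x\in\R.
\]
This would be obvious with the largest weight in place of $L$. For equal
weights it is an equality at every atom of $S$. We combine it with two
identities belonging to Stein's method~\cite{Stein}. A weight much larger
than $L$ is first removed by induction, a device familiar from tail bounds
for Rademacher sums such as~\cite{BD}.

Section~\ref{Sec:General} passes to general symmetric summands. The
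uniform law on $\{\pm\alpha,\pm\beta\}$ is the law of
$\frac{\alpha+\beta}2\epsilon_1+\frac{\alpha-\beta}2\epsilon_2$, and this
splitting lowers the Lyapunov ratio. The gain is large enough to exclude a
worst counterexample in which some $|X_i|$ is not constant. Stationarity
of a worst counterexample is also used, in a different way, in~\cite{HC}.

Sections~\ref{Sec:Elem} and~\ref{Sec:Normal} collect auxiliary
inequalities. The only numerical inputs are a few values of $\Phi$ and
$\phi$.

\section{Two elementary inequalities}\label{Sec:Elem}

\begin{Lem}\label{Lem:Z}
Let $Z\ge0$ be a bounded random variable, and let $v>0$,
$b\in\mathopen]0,1]$, and $r_-,r_+\ge0$. Put
\[
 D\coloneqq\E Z,\quad m(t)\coloneqq\PP(Z<t),\quad
 \tau(t)\coloneqq\E(D-Z;Z<t),\quad
 \rho\coloneqq mr_-+(1-m)r_++\tau,
\]
and assume that
\begin{equation}\label{Eq:Z_hyp}
 v\,m(t)\le br_++b\rho(t)+\int_0^t\rho(u)\dd u\qquad\text{for }t>0.
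\end{equation}
Then
\[
 \Psi\coloneqq\tfrac12\E Z+\tfrac14\E Z^2\ \ge\ (1-b)\,\frac{v-r_--r_+}{v+1}.
\]
\end{Lem}

\begin{proof}
Let $r\coloneqq r_-+r_+$ and $\delta\coloneqq1-b$. If $D=0$, then $t\to0$
in~\eqref{Eq:Z_hyp} yields $v\le br\le r$, and we are done. So let $D>0$.
We have $0\le\tau\le Dm$, and $\tau(t)=\E(Z-D;Z\ge t)$ yields
$\int_0^\infty\tau=\E Z^2-D^2$. We now fix
\[
 t\coloneqq D+\sqrt{D^2+2bD},\quad w\coloneqq t+b,\quad m\coloneqq m(t),
 \quad U\coloneqq\frac1m\Big(b\tau(t)+\int_0^t\tau\Big),
\]
where $m\ge1-D/t>0$ by Markov's inequality. Then $t^2=2Dw$ and
$0\le U\le Dw=t^2/2$. We have $\int_0^t\rho\le tmr_-+Dr_++\int_0^t\tau$
and
\[
 \frac{D+2b}m\le\frac{t(D+2b)}{t-D}=t+2b.
\]
Hence \eqref{Eq:Z_hyp}, divided by $m$, yields
\[
 v\le wr_-+\Big(\frac{D+2b}m-b\Big)r_++U\le wr+U.
\]
If $v>U$, it follows that $v-r\le U+(v-U)(1-\frac1w)$, while
$v+1=(1+U)+(v-U)$. Thus
\begin{equation}\label{Eq:Z_max}
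 \frac{v-r}{v+1}\le\max\Big\{1-\frac1w\,,\,\frac U{1+U}\Big\},
\end{equation}
and this is trivially true also if $v\le U$. For the first term of the
maximum, we have
\[
 \delta\Big(1-\frac1w\Big)=\frac{\delta(t-\delta)}w\le\frac{t^2}{4w}
 =\frac D2\le\Psi.
\]
For the second, we add the two inequalities
\[
 \E Z^2-D^2\ge\int_0^t\tau\ge m(U-bD),\qquad
 D^2\ge(1-m)Dt\ge(1-m)(U-bD)
\]
to get $\E Z^2\ge U-bD$. With $u\coloneqq\sqrt{2U}\le t$ we have
$D=\frac{t^2}{2(t+b)}\ge\frac U{u+b}$, and therefore
\[
 4\Psi\ge(2-b)D+U\ge U\,\frac{u+2}{u+b}\ge\frac{4\delta U}{1+U}.
\]
The last step holds since $4\delta(u+b)\le(u+1)^2$ and
$(u+2)(1+U)-(u+1)^2=\frac12u^3-u+1>0$. Now \eqref{Eq:Z_max} yields the
claim.
\end{proof}

\begin{Lem}\label{Lem:s}
Let $s,\lambda>0$ and $\delta\coloneqq s^2-1$, with $\lambda^2\ge2\delta$.
Then
\begin{equation}\label{Eq:s}
 1-s^3+\tfrac32\delta s^3+0.35\,s^3(\delta-2\log s)
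 \ \le\ \frac{\delta^2}\lambda+\lambda\delta(s^3-1).
\end{equation}
\end{Lem}

\begin{proof}
We have $1-s^3+\frac32\delta s^3=(s-1)^2(1.5s^3+3s^2+2s+1)$ and
\[
 \delta-2\log s=(s-1)^2+2\int_1^s\frac{u-1}u\dd u
 \le(s-1)^2\Big(1+\frac1{s\wedge1}\Big).
\]
So it is enough to prove $A\le B$ for
\[
 A\coloneqq1.85s^3+3s^2+2s+1+0.35s^2(s\vee1),\qquad
 B\coloneqq\frac{(s+1)^2}\lambda+\lambda(s+1)(s^2+s+1).
\]

Let $s\le1.3$. The difference $A-1.12(s+1)^3$ is at most
$s(0.73s^2-1.36)$ if $s\le1$, and at most $s(1.08s^2-0.36s-1.36)$
otherwise, so it is negative. The arithmetic-geometric mean inequality and
$s^2+s+1\ge\frac34(s+1)^2$ yield
$B\ge\sqrt3\,(s+1)^{5/2}\ge1.14(s+1)^3>A$.

Let $s\ge1.3$. Then $\lambda\ge\sqrt{2(s^2-1)}\ge0.9s>1$. Since $B$ is
increasing in $\lambda\ge1$, we get $B\ge4+0.9s(s^3+2s^2+2s+1)$ and
\[
 B-A\ge0.9s^4-0.4s^3-1.2s^2-1.1s+3.
\]
This polynomial is convex on $[1,\infty[$, and both its value and its
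derivative at $1.3$ exceed $1$. Hence it is positive for $s\ge1.3$.
\end{proof}

\section{Inequalities for the normal law}\label{Sec:Normal}

We write Mills' ratio in the form
\[
 M(x)\coloneqq\frac{\Phi(x)}{\phi(x)}=\int_0^\infty\e^{xt-t^2/2}\dd t
 \qquad\text{for }x\in\R.
\]
The integral shows that $M$ is log-convex and that all its derivatives are
positive. We have
\begin{equation}\label{Eq:M}
 M'=1+xM,\qquad M''=x+(1+x^2)M,\qquad M'''=2+x^2+(3x+x^3)M.
\end{equation}

\begin{Lem}\label{Lem:Mills}
{\rm\textbf{(a)}} $2cM''(0)=1$, $\ 2cM''(-0.28)<\frac23$, and
$M''(-1)<0.312$.

\smallskip\noindent{\rm\textbf{(b)}} $M'''(-0.24)<1.3$, and
$y^2M'''(-y)\le4\e^{-2}$ for $y>0$.

\smallskip\noindent{\rm\textbf{(c)}} With
$\kappa\coloneqq M'''(-\frac12)$, we have $\kappa<0.826$ and
$\int_\R(M'''(-|t|)-\kappa)_+\dd t<0.49$.

\smallskip\noindent{\rm\textbf{(d)}} The function
$\eta(x)\coloneqq\phi(x)/\Phibar(x)-x$ is positive and decreasing, with
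$\eta(0)<1$ and $\eta(0.28)>0.7$.
\end{Lem}

\begin{proof}
The second claim in (b) follows from $(yt)^2\e^{-yt}\le4\e^{-2}$. The
integral in (c) equals $2M''(0)-2M''(-\frac12)-\kappa$. In (d) we have
$\eta(x)=(\log M)'(-x)$. The numerical claims follow from~\eqref{Eq:M} and
\begin{gather*}
 M(0)=1.253314\ldots,\quad M(-0.24)=1.04527\ldots,\quad
 M(-0.28)=1.01598\ldots,\\
 M(-0.5)=0.876364\ldots,\quad M(-1)=0.655679\ldots.\qedhere
\end{gather*}
\end{proof}

\begin{Lem}\label{Lem:d}
Let $y>0$ and $d\coloneqq\Phi(y)-\frac12$. Then $d<0.31+0.087y$. If
$y\le1.14$, then $d\,(1+y^2/6)<cy$.
\end{Lem}

\begin{proof}
The first claim follows by taking the tangent to $\Phi$ at $1.75$, where
$\Phi=0.9599\ldots$ and $\phi=0.0862\ldots$. For the second, we use the
inequality $d<cy\exp(-y^2/6+y^4/90)$, valid for $y>0$ by
\cite[Lemma~3.2]{MS}, and $\log(1+u)\le u-\frac25u^2$ for
$u\coloneqq y^2/6\le0.3$.
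\end{proof}

The maximum of $|\phi'''(z)|=|3z-z^3|\phi(z)$ is attained for
$z^2=3-\sqrt6$, and so
\begin{equation}\label{Eq:phi3}
 \|\phi'''\|_\infty<1.39\,c.
\end{equation}

\begin{Lem}\label{Lem:OneSign}
For $x\in\R$, $a\in\mathopen]0,1\mathclose[$, and a random sign
$\epsilon$, we have
\[
 \E\,\Phi\Big(\frac{x-a\epsilon}{\sqrt{1-a^2}}\Big)-\Phi(x)
 \ \le\ \frac{0.116\,c\,a^4}{(1-a^2)^{3/2}}.
\]
\end{Lem}

\begin{proof}
Let $G_s(y)\coloneqq\Phi\big((x-y)/\sqrt{1-s^2}\big)$ and
$\psi(s)\coloneqq\E G_s(s\epsilon)$. Then $\partial_sG_s=-sG_s''$, and the
error bound for the trapezoidal rule yields
\[
 \psi'(s)=\frac12\Big(\int_{-s}^sG_s''(y)\dd y-sG_s''(s)-sG_s''(-s)\Big)
 \le\frac{\|\phi'''\|_\infty\,s^3}{3(1-s^2)^2}.
\]
The derivative of $\frac14s^4(1-s^2)^{-3/2}$ is
$s^3(1-\frac14s^2)(1-s^2)^{-5/2}\ge s^3(1-s^2)^{-2}$. It remains to
integrate over $[0,a]$ and to use~\eqref{Eq:phi3}.
\end{proof}

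\section{Lemmas on Rademacher sums}\label{Sec:Rad}

In this section, $S=\sum_{i=1}^na_i\epsilon_i$ is a Rademacher sum with
positive weights, $F$ is its distribution function, and
\[
 S_i\coloneqq S-a_i\epsilon_i,\qquad v\coloneqq\sum_ia_i^2,\qquad
 a\coloneqq\max_ia_i,\qquad b\coloneqq\frac1v\sum_ia_i^3\le a.
\]
For $x\in\R$, we put
\begin{align*}
 R(x)&\coloneqq\sum_i\frac{a_i}2\,\PP(-a_i<S_i-x\le a_i),\\
 h(x)&\coloneqq\sum_i\frac{a_i}2\,\E(S_i-x;\,-a_i<S_i-x\le a_i),\\
 H(x)&\coloneqq\sum_i\frac{a_i}4\,\E\big(a_i^2-(S_i-x)^2\big)_+.
\end{align*}
These functions are right continuous and have compact support. The
function $H$ is even. Outside the finite support of $S$, the function $R$
is even and $h$ is odd. Conditioning on $S_i$ in the $i$-th term shows
that
\begin{equation}\label{Eq:RhH}
 R(x)=\E(S;S>x),\qquad h(x)=vF(x)-\int_{-\infty}^xR,\qquad
 H(x)=\int_{-\infty}^xh.
\end{equation}
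In particular, $R$ increases on $\mathopen]-\infty,0]$ and decreases on
$[0,\infty[$, and its maximum is
$R_0\coloneqq R(0)=\frac12\E|S|\le\frac12\sqrt v$. The definitions further
yield
\begin{equation}\label{Eq:H_basic}
 \int_{-\infty}^0R=\frac v2,\qquad 0\le H\le\frac{a^2}2R,\qquad
 \int_\R H=\frac13\sum_ia_i^4.
\end{equation}

\begin{Lem}\label{Lem:Key}
We have $\displaystyle|h|+\frac H{2a}\le bR$ on $\R$.
\end{Lem}

\begin{proof}
We use induction on $n$. By symmetry and right continuity, it is enough to
prove the claim with $h$ in place of $|h|$. For $n=1$ it follows from
$y+(a^2-y^2)/(4a)\le a$ for $|y|\le a$.

For the induction step, we split off a largest weight and rescale it to
$1$. So let the claim hold for $S$, with $a\le1$. We mark with a tilde the
quantities belonging to $S+\epsilon_{n+1}$. Then
\[
 \tilde b=\frac{vb+1}{v+1}=b+\frac{1-b}{v+1}=1-\frac{(1-b)v}{v+1}.
\]
Fix $x\in\R$, and put $Y\coloneqq S-x$, $I\coloneqq\PP(-1<Y\le1)$, and
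$\Sigma\coloneqq R(x-1)+R(x+1)$. The definitions and the induction
hypothesis yield $2\tilde R(x)=\Sigma+I$ and
\[
 2\tilde h(x)+\tilde H(x)\le b\Sigma+\E\Big(Y+\frac{1-Y^2}4;\,-1<Y\le1\Big).
\]
If $I=0$, we are done because $b\le\tilde b$. Otherwise, let $Z$ have the
conditional law of $1-Y$ given $-1<Y\le1$, let
$r_\pm\coloneqq R(x\pm1)/I$, and use the notation of Lemma~\ref{Lem:Z}.
The last expectation equals $I(1-\Psi)$. So we need
$b\Sigma+I(1-\Psi)\le\tilde b(\Sigma+I)$, and this is exactly the
conclusion of Lemma~\ref{Lem:Z}.

It remains to check~\eqref{Eq:Z_hyp}. For $0<t\le2$, the first identity
in~\eqref{Eq:RhH} yields
\[
 R(x+1-t)/I=r_++(x+1-D)\,m(t)+\tau(t).
\]
For $t=2$, this says that $x+1-D=r_--r_+$. Hence $R(x+1-t)=I\rho(t)$. Now
the second identity in~\eqref{Eq:RhH} and $|h|\le bR$ yield
\[
 vI\,m(t)=h(x+1)-h(x+1-t)+I\int_0^t\rho
 \ \le\ I\Big(br_++b\rho(t)+\int_0^t\rho\Big).
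\]
This is \eqref{Eq:Z_hyp} for $t\le2$. It persists for $t>2$, since $m=1$
and $\rho=r_-\ge0$ on $[2,\infty[$.
\end{proof}

For the rest of this section, let $v=1$. Then $b=L$ and
$a^3\le L\le a\le1$. We put
\[
 \Delta\coloneqq F-\Phi,\qquad\gamma\coloneqq\frac1{2a},\qquad
 W(x)\coloneqq\int_{-\infty}^xM'''(t)H(t)\dd t.
\]
The function $W$ is nonnegative and increasing, and $W(0)>0$.

\begin{Lem}\label{Lem:Stein}
For $x\in\R$, we have
\begin{align}
 \Delta(x)&=h(x)-xH(x)+\Phibar(x)W(x)-\Phi(x)W(-x),\label{Eq:Stein1}\\
 R(x)&=\phi(x)-xh(x)+(1+x^2)H(x)-\phi(x)\big(W(x)+W(-x)\big).
 \label{Eq:Stein2}
\end{align}
\end{Lem}

\begin{proof}
By~\eqref{Eq:RhH}, we have $\mathrm dR=-x\dd F$,
$\mathrm dh=\mathrm dF-R\dd x$, and $\mathrm dH=h\dd x$. With $M'-xM=1$,
this yields $\mathrm d(MR+M'h-M''H)=\mathrm dF-M'''H\dd x$. Hence
\begin{align*}
 F(x)&=M(x)R(x)+M'(x)h(x)-M''(x)H(x)+W(x),\\
 1-F(x)&=M(-x)R(x)-M'(-x)h(x)-M''(-x)H(x)+W(-x),
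\end{align*}
where the second line follows from the first by symmetry and right
continuity. In view of~\eqref{Eq:M}, combining the two lines with the
coefficients $\Phibar(x)$ and $-\Phi(x)$ gives~\eqref{Eq:Stein1}, and
multiplying their sum by $\phi(x)$ gives~\eqref{Eq:Stein2}.
\end{proof}

In the next two lemmas we assume that
\begin{equation}\label{Eq:a_small}
 a^2\le\tfrac73L^2.
\end{equation}
Then $a^8\le L^2a^2\le\frac73L^4$ and $L+\gamma\ge\sqrt{2L/a}$. Together
with~\eqref{Eq:H_basic}, this yields
\begin{equation}\label{Eq:Conseq}
 H\le\tfrac76L^2R_0,\qquad\int_\R H\le\frac{aL}3\le0.51L^2,\qquad
 a^2\le1.24L,\qquad L+\gamma\ge1.14.
\end{equation}
By~\eqref{Eq:Stein2}, we have $R_0\le c+H(0)\le c+\frac76L^2R_0$, and
hence
\begin{equation}\label{Eq:L_small}
 R_0\le1.073\,c\quad\text{and}\quad H\le\tfrac12L^2
 \qquad\text{if }L\le0.24.
\end{equation}

\begin{Lem}\label{Lem:Left}
Assume~\eqref{Eq:a_small}. Then $\Delta(-y)<cL$ for $y>0$.
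\end{Lem}

\begin{proof}
Let $d\coloneqq\Phi(y)-\frac12$. If $y\le L$, then $F(-y)\le\frac12$
yields $\Delta(-y)\le d<cL$. So let $y>L$. With
$G\coloneqq\int_{-\infty}^{-y}R=F(-y)-h(-y)$, the monotonicity of $R$
gives
\begin{equation}\label{Eq:yR}
 yR(-y)\le\tfrac12-G.
\end{equation}
Hence Lemma~\ref{Lem:Key} yields
$F(-y)\le G+\frac Ly(\frac12-G)-\gamma H(y)$, that is,
\[
 \Delta(-y)\le\frac{Ld}y+\Big(1-\frac Ly\Big)\big(G-\Phi(-y)\big)-\gamma H(y).
\]
By~\eqref{Eq:Stein1} and $W(y)\ge W(-y)$, we have
$G-\Phi(-y)\le yH(y)+2d\,W(-y)$. We put
\[
 \omega\coloneqq\frac{2W(-y)}{L^2}
 =\frac1{L^2}\int_{|t|>y}M'''(-|t|)H(t)\dd t\ \le\ 0.51\,M'''(-y)
\]
and use $L(1-L/y)\le y/4$ and $L+\gamma\ge1.14$ to get
\begin{equation}\label{Eq:Left}
 \frac{\Delta(-y)}L\le\frac dy+\frac{d\,y\,\omega}4+(y-1.14)\frac{H(y)}L.
\end{equation}

We claim that $\omega<\frac23$. For $y\ge0.24$, this follows from
Lemma~\ref{Lem:Mills}(b). For $y<0.24$ we have $L<0.24$, so that
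Lemma~\ref{Lem:Mills}(c), \eqref{Eq:Conseq}, and \eqref{Eq:L_small} yield
\[
 \omega\le0.826\cdot0.51+\tfrac12\cdot0.49=0.66626<\tfrac23.
\]

If $y\le1.14$, then \eqref{Eq:Left} and Lemma~\ref{Lem:d} now give
$\Delta(-y)/L\le\frac dy(1+\frac{y^2}6)<c$.

If $y>1.14$, then $\frac14d\,y\,\omega\le0.035/y$ by
Lemma~\ref{Lem:Mills}(b) and $d\le\frac12$. Further, \eqref{Eq:H_basic},
\eqref{Eq:yR}, and \eqref{Eq:Conseq} yield $H(y)\le a^2/(4y)\le0.31L/y$.
Hence \eqref{Eq:Left} and Lemma~\ref{Lem:d} give
\[
 \frac{\Delta(-y)}L\le0.31+\frac{d+0.035-0.3534}y<0.397<c.\qedhere
\]
\end{proof}

\begin{Lem}\label{Lem:Right}
Assume~\eqref{Eq:a_small}. Then $\Delta(x)<cL$ for $x\ge0$.
\end{Lem}

\begin{proof}
Suppose that $x\ge0$ and $\Delta(x)\ge cL$. Then in particular
$cL\le\Phibar(x)$.

\smallskip\emph{Step 1: We have $L\le\gamma$.}
Otherwise $aL>\frac12$. Since $a^3\le L\le a$, this implies $a>0.707$ and
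$L>0.594$, hence $\Delta(x)>0.236$. Conditioning on the sign with the
largest weight, and using symmetry and Chebyshev's inequality for the
remaining sum, we get
\begin{equation}\label{Eq:Cheb}
 F(x)\le\frac12+\frac14\min\Big\{1,\frac{1-a^2}{(a-x)^2}\Big\}
 \qquad\text{if }x<a.
\end{equation}
As also $\Phibar(0.707)<\frac14$, we have $\Delta(x)\le\frac14$ in any
case. Hence $L<0.627$ and $a>0.797$. Now $\Phibar(0.797)<0.22$ forces
$x<a$. Therefore $\Phi(x)<0.75-0.236$ and $x<0.04$. But then
\eqref{Eq:Cheb} yields $\Delta(x)<0.16$, a contradiction.

\smallskip\emph{Step 2: Reduction to an integral of $H$.}
Lemmas~\ref{Lem:Stein} and~\ref{Lem:Key} and Step~1 yield
\[
 \Delta(0)=h(0)\le LR_0-\gamma H(0)<cL+(L-\gamma)H(0)\le cL,
\]
so that $x>0$. Let $Q\coloneqq W(x)-W(-x)$. Omitting the argument $x$, we
get from Lemma~\ref{Lem:Stein}
\[
 \Delta\le h-xH+\Phibar Q,\qquad R\le\phi-xh+(1+x^2)H-\phi Q.
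\]
Inserting the second inequality into $h\le LR-\gamma H$ gives
\[
 (1+Lx)h\le L\phi+(L+Lx^2-\gamma)H-L\phi Q.
\]
Hence $(1+Lx)\Delta\le L\phi-(x+\gamma-L)H+(1-L\eta)\Phibar Q$, with
$\eta$ from Lemma~\ref{Lem:Mills}(d). Our assumption $\Delta(x)\ge cL$
thus implies
\begin{equation}\label{Eq:A_lower}
 A\coloneqq\big(1-L\eta(x)\big)\Phibar(x)Q
 \ \ge\ (x+\gamma-L)H(x)+L\big(c-\phi(x)\big)+cL^2x.
\end{equation}

We have $Q=\int_0^x\big(M'''(t)+M'''(-t)\big)H(t)\dd t$, and the first
factor of the integrand increases, by the convexity of $M'''$. By
$|h|\le LR_0$ and \eqref{Eq:Conseq}, the second factor is bounded by the
decreasing function
\[
 t\mapsto\min\big\{H(x)+LR_0(x-t),\ \tfrac76L^2R_0\big\}.
\]
By~\eqref{Eq:M}, the mean of the first factor over $[0,x]$, multiplied by
$\Phibar(x)$, equals
\[
 k(x)\coloneqq1+\frac{2\Phi(x)-1}x\,M''(-x)\ \le\ 1+2cM''(-x)\ \le\ 2.
\]
So Chebyshev's integral inequality shows that, for any
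$K\ge(1-L\eta(x))k(x)$ and any $u\in[0,x]$,
\begin{equation}\label{Eq:A_upper}
 A\le KuH(x)+KR_0\Big(\tfrac12Lu^2+\tfrac76L^2(x-u)\Big).
\end{equation}

\smallskip\emph{Step 3: The bounds \eqref{Eq:A_lower} and
\eqref{Eq:A_upper} are incompatible.} There are three cases.

(i) Let $x\ge1$. We take $u=0$ and $K=1+0.312/x$, which is allowed by
Lemma~\ref{Lem:Mills}(a). With $R_0\le\frac12$ we get
$A\le\frac7{12}L^2(x+0.312)$. Since $L\le\Phibar(x)/c$ and since
$(x+1)\Phibar(x)$ decreases on $[1,\infty[$, it follows that
\[
 A-cL^2x\le0.185(x+1)L^2\le0.37\,\frac{\Phibar(1)}c\,L<0.15L.
\]
This contradicts~\eqref{Eq:A_lower}, as $c-\phi(1)=0.156\ldots$.

(ii) Let $x\le1$, and let $x\ge0.28$ or $L\ge0.24$. Then $K=\frac53$ is
allowed: by Lemma~\ref{Lem:Mills}(a) if $x\ge0.28$, and otherwise by
Lemma~\ref{Lem:Mills}(d) and $2(1-0.24\cdot0.7)<\frac53$. With
$u=\frac35x$ and $R_0\le\frac12$ we get
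\[
 A\le xH(x)+0.15Lx^2+\tfrac7{18}L^2x.
\]
Here $\frac7{18}<c$, and $c-\phi(x)\ge(c-\phi(1))x^2>0.15x^2$ by concavity
in $x^2$. This contradicts \eqref{Eq:A_lower}, in view of Step~1.

(iii) Let $x\le0.28$ and $L\le0.24$. We take $K=2$. Here $\gamma-L>1$, so
that $2u\le x+\gamma-L$. We also have $c-\phi(x)\ge0.49\,cx^2$, and
$R_0\le1.073\,c$ by~\eqref{Eq:L_small}. So it is enough to find
$u\in[0,x]$ with
\[
 1.073\big(u^2+\tfrac73L(x-u)\big)<0.49x^2+Lx.
\]
If $x\le\frac32L$, then $u=x$ will do. If $x>\frac32L$, then $u=x/2$ will
do, the left hand side then being at most $0.27x^2+1.26Lx$.
\end{proof}

\begin{Lem}\label{Lem:Rad}
Inequality~\eqref{Eq:Goal} holds for every Rademacher sum with variance $1$.
\end{Lem}

\begin{proof}
We use induction on $n$. Under~\eqref{Eq:a_small}, which includes the case
$n=1$, Lemmas~\ref{Lem:Left} and~\ref{Lem:Right} apply. Otherwise we have
$L\le0.655a$ and $a<1$. We condition on the sign with the largest weight,
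apply the induction hypothesis to the remaining sum, and use
Lemma~\ref{Lem:OneSign}. This gives
\[
 \Delta(x)<c\,\frac{L-a^3+0.116a^4}{(1-a^2)^{3/2}}.
\]
The right hand side is at most $cL$, because
$(1-a^2)^{3/2}\ge1-\frac32a^2+\frac38a^4$ and
\[
 0.116a^4+L\big(\tfrac32a^2-\tfrac38a^4\big)
 \le a^3\,(0.9825+0.116a-0.245a^2)<a^3.\qedhere
\]
\end{proof}

\section{General symmetric summands, proof of the main result}
\label{Sec:General}

\begin{Lem}\label{Lem:L_large}
In the situation of Theorem~{\rm\ref{Thm:Main}(a)},
inequality~\eqref{Eq:Goal} holds if $L\ge1$.
\end{Lem}

\begin{proof}
Let $\sigma=1$ and $S\coloneqq\sum_iX_i$. By symmetry we have
$\Delta\le\frac12<1.26\,c$. So we may assume $L\le1.26$, and we show that
then $\Delta<c$.

For $x\le-1.2$ we have $\Delta(x)\le1/(2x^2)<0.35$. For $-1.2\le x<0$ we
have $\Delta(x)\le\frac12-\Phi(-1.2)<0.39$. For $x\ge0.459$ we have
$\Delta(x)\le\Phibar(x)<0.33$.

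Let now $0\le x<0.459$ and $\mu\coloneqq\E|S|$. For $s\in\R$, $\alpha\ge0$,
and a random sign $\epsilon$, we have
\[
 \E\,\alpha\epsilon\,(s+\alpha\epsilon)|s+\alpha\epsilon|
 =\alpha\int_{-\alpha}^\alpha|s+u|\dd u\le2\alpha^2|s|+\alpha^3.
\]
With $\E|S-X_i|\le\mu$, this yields
$\E|S|^3=\sum_i\E X_iS|S|\le2\mu+L$. Hence
$1=(\E S^2)^2\le\mu\,\E|S|^3\le\mu(2\mu+1.26)$, and so $\mu>0.459$. Since
$\mu\le x+\PP(|S|>x)^{1/2}$, we get
\[
 1-F(x)\ge\tfrac12(0.459-x)^2\ge0.385\,(0.459-x)-\tfrac12\,0.385^2
 >0.102-0.385x.
\]
By concavity and $\Phi(0.459)=0.6768\ldots$, we have
$\Phi(x)\ge\frac12+0.385x$. Thus $\Delta(x)<0.398<c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
(a) We prove~\eqref{Eq:Goal}, for all $n$ simultaneously, by induction on
the number of indices $i$ for which $|X_i|$ is not almost surely constant.
If this number is zero, Lemma~\ref{Lem:Rad} applies.

So let $|X_n|$ be nonconstant. The law of $X_n^2$ is a mixture of laws
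with the same mean, each concentrated on at most two points of
$[0,\infty[$; see for example~\cite{Pinelis}. As long as $\E X_n^2$ is
fixed, both sides of~\eqref{Eq:Goal} are affine in the law of $X_n$. Hence
we may assume that $|X_n|$ takes exactly two values $\alpha$ and $\beta$,
labelled such that $\PP(|X_n|=\beta)\le\frac12$.

For $t\in[0,1]$, let $S^{(t)}$ be the sum obtained by replacing $X_n$ with
a symmetric variable whose modulus is $\beta$ with probability $t/2$ and
$\alpha$ otherwise. Let $V_t$ be the variance of $S^{(t)}$, and let $B_t$
be the sum of the third absolute moments of its summands. We fix
$\xi\in\R$ and have to show that
\[
 J(t)\coloneqq\PP(S^{(t)}\le\xi)-\Phi\big(\xi V_t^{-1/2}\big)
 -cB_tV_t^{-3/2}
\]
is negative for $t\in\mathopen]0,1]$.

We first consider the endpoints. If $V_0>0$, then $J(0)<0$ by the
induction hypothesis. If $V_0=0$, then $J(t)\to-\infty$ for $t\to0$. For
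$t=1$, the last summand has the law of
$\frac{\alpha+\beta}2\epsilon_1+\frac{\alpha-\beta}2\epsilon_2$. The
induction hypothesis, applied to the resulting sum of $n+1$ terms, yields
\begin{equation}\label{Eq:J1}
 J(1)<-c\,\Gamma V_1^{-3/2},\qquad\text{where }
 \Gamma\coloneqq\frac{\alpha^3+\beta^3}2
 -\frac{(\alpha+\beta)^3+|\alpha-\beta|^3}8.
\end{equation}
With $p\coloneqq\alpha\vee\beta$ and $q\coloneqq\alpha\wedge\beta$, we
have $\Gamma=\frac14(p-q)^2(p+2q)>0$.

Suppose that $J$ is not negative everywhere. Then there is a
$t_*\in\mathopen]0,1\mathclose[$ with $J(t_*)\ge0$ and $J'(t_*)=0$. After
rescaling $\xi$ and all summands, we may assume $V_{t_*}=1$. By
Lemma~\ref{Lem:L_large}, we have $\ell\coloneqq B_{t_*}<1$. We put
\[
 s\coloneqq\sqrt{V_1},\qquad
 \delta\coloneqq s^2-1=(1-t_*)\frac{\beta^2-\alpha^2}2,\qquad
 \lambda\coloneqq\frac{\beta^3-\alpha^3}{\beta^2-\alpha^2}
 =\frac{p^2+pq+q^2}{p+q}.
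\]
Then $\lambda^2\ge p^2\ge2\delta$. Since
$(p+2q)(p^2+pq+q^2)=(p+q)^3+q^3$, we also have
\begin{equation}\label{Eq:Gamma}
 \lambda\Gamma\ge\tfrac14(p^2-q^2)^2\ge\delta^2.
\end{equation}

We can write $J(t)=\PP(S^{(t)}\le\xi)-U(V_t)$ with
\[
 U(V)\coloneqq\Phi\big(\xi V^{-1/2}\big)
 +c\,\big(\ell+\lambda(V-1)\big)V^{-3/2}.
\]
Both $\PP(S^{(t)}\le\xi)$ and $V_t$ are affine in $t$. So $J'(t_*)=0$
yields
\begin{equation}\label{Eq:Taylor}
 J(t_*)-J(1)=U(s^2)-U(1)-U'(1)\,\delta.
\end{equation}
The second derivative of $V\mapsto\Phi(\xi V^{-1/2})$ equals
$\phi'''(\xi V^{-1/2})/(4V^2)$, which is at most $0.35\,c/V^2$
by~\eqref{Eq:phi3}. Hence the right hand side of~\eqref{Eq:Taylor} is at
most
\[
 0.35\,c\,(\delta-2\log s)+c\,\ell\,\big(s^{-3}-1+\tfrac32\delta\big)
 +c\lambda\delta\,(s^{-3}-1).
\]
The factor of $\ell$ is nonnegative by convexity, so we may replace $\ell$
with $1$. Lemma~\ref{Lem:s} and \eqref{Eq:Gamma} then yield
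\[
 J(t_*)-J(1)\le\frac{c\,\delta^2}{\lambda s^3}\le c\,\Gamma s^{-3}.
\]
This contradicts $J(t_*)\ge0$ and~\eqref{Eq:J1}, and completes the
induction.

\smallskip
(b) For $X_i=\epsilon_i$ and even $n\to\infty$, we have $L=n^{-1/2}$ and
$\Delta(0)=\binom n{n/2}2^{-n-1}\sim cL$.
\end{proof}

\begin{proof}[Proof of Remark~\ref{Rem:Main}]
(a) This is Theorem~\ref{Thm:Main}(a) for $X_i=a_i\epsilon_i$.

(b) Given $|Y_1|,\ldots,|Y_n|$, the quotient $\sum_iY_i/V$ has the law of
a Rademacher sum with the weights $|Y_i|/V$. We apply (a) conditionally
and integrate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bentkus} Bentkus, V. (1994). On the asymptotical behavior of the
constant in the Berry-Esseen inequality. \emph{J. Theoret. Probab.}
\textbf{7}, 211--224.

\bibitem{BD} Bentkus, V.K. and Dzindzalieta, D. (2015). A tight Gaussian
bound for weighted sums of Rademacher random variables. \emph{Bernoulli}
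\textbf{21}, 1231--1237.

\bibitem{Chist} Chistyakov, G.P. (2002, 2003). A new asymptotic expansion
and asymptotically best constants in Lyapunov's theorem, I, II, III.
\emph{Theory Probab. Appl.} \textbf{46}, 226--242 and 516--522;
\textbf{47}, 395--414.

\bibitem{Ess} Esseen, C.-G. (1956). A moment inequality with an
application to the central limit theorem. \emph{Skand. Aktuarietidskr.}
\textbf{39}, 160--170.

\bibitem{GR} Goldstein, L. and Reinert, G. (1997). Stein's method and the
zero bias transformation with application to simple random sampling.
\emph{Ann. Appl. Probab.} \textbf{7}, 935--952.

\bibitem{HC} He, H. and Cheng, G. (2026). The Berry-Esseen constant
conjecture is eventually true. arXiv:2609.06358.

\bibitem{HM} Hipp, C. and Mattner, L. (2007). On the normal approximation
to symmetric binomial distributions. \emph{Teor. Veroyatn. Primen.}
\textbf{52}, 610--617.

\bibitem{KK} Keller, N. and Klein, O. (2022). Proof of Tomaszewski's
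conjecture on randomly signed sums. \emph{Adv. Math.} \textbf{407},
108558. arXiv:2006.16834.

\bibitem{Kol} Kolmogorov, A.N. (1953). Some recent work on limit theorems
of probability theory (in Russian). \emph{Vestnik Moskov. Univ.}, no.~10,
29--38.

\bibitem{MS} Mattner, L. and Schulz, J. (2014). On normal approximations
to symmetric hypergeometric laws. arXiv:1404.7657.

\bibitem{Pinelis} Pinelis, I. (2009). Optimal two-value zero-mean
disintegration of zero-mean random variables. \emph{Electron. J. Probab.}
\textbf{14}, 663--727.

\bibitem{Prawitz} Prawitz, H. (1975). On the remainder in the central
limit theorem. \emph{Scand. Actuar. J.}, 145--156.

\bibitem{Schulz} Schulz, J. (2016). \emph{The optimal Berry-Esseen
constant in the binomial case.} Dissertation, Universit\"at Trier.

\bibitem{ShevSym} Shevtsova, I.G. (2013). Moment estimates for the
exactness of normal approximation with specified structure for sums of
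independent symmetrical random variables. \emph{Theory Probab. Appl.}
\textbf{57}, 468--496.

\bibitem{Shev2013} Shevtsova, I.G. (2013). On the absolute constants in
the Berry-Esseen inequality and its structural and nonuniform improvements
(in Russian). \emph{Inform. Primen.} \textbf{7}, no.~1, 124--125.

\bibitem{Stein} Stein, C. (1972). A bound for the error in the normal
approximation to the distribution of a sum of dependent random variables.
\emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.} \textbf{2},
583--602.

\end{thebibliography}
\end{document}
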